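# KdV with bounded and almost periodic data: the sharp regularity threshold and the sharp growth rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Korteweg–de Vries equation has a unique global solution, bounded on bounded time intervals, for every datum in the Hölder space $C^s(\mathbb R)$ with $s>3/2$. No decay, smallness, arithmetic or spectral assumption is made, and spatial almost periodicity is preserved. The threshold is exact: some limit-periodic data in $C^{3/2}$ admit no bounded solution on any time interval. Over the unit ball of $C^s$, the largest amplitude at time $t$ is comparable to $t^{2/(2s+1)}$. For smooth data the growth is slower than any power. Nevertheless, for generic smooth limit-periodic data the solution is unbounded in time at every point.

## 1. Introduction

We study real solutions of
$$q_t+q_{xxx}=6qq_x,\qquad q(0)=q_0. \tag{KdV}$$
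Deift [D] conjectured that almost periodic data give solutions that are almost periodic in time. He pointed out that even short-time existence was unknown.

### Previous results

*Thick spectra.* Fillman [F] showed that a dense set of limit-periodic operators have homogeneous, purely absolutely continuous spectrum. Under hypotheses of this kind on $-\partial_x^2+q_0$, inverse spectral theory solves (KdV) and confirms the conjecture [E, BDGL, EVY]. This covers small analytic quasi-periodic data with Diophantine frequencies [DG, BDGL]. Such hypotheses fail for generic limit-periodic potentials [A, DFL].

*General data.* Local results for quasi-periodic data are in [T, S]. Kotani [Ko] constructed global classical solutions for smooth ergodic data. Zhang [Z1] extended this to all $q_0\in W^{5,\infty}$, the best general existence theorem for bounded data known to me; see also [KKZ]. For cubic NLS, global bounded solutions and persistence of spatial almost periodicity were obtained in [Kl, KWXZ].

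*Counterexamples.* Chapouto, Killip and Vişan [CKV] found continuous almost periodic data whose solution stays bounded but becomes discontinuous. Zhang [Z2] showed that almost periodicity in time can fail for smooth limit-periodic data.

*Uniqueness.* A **bounded solution** on a time interval $I$ is a distributional solution in $L^\infty(I\times\mathbb R)$ that is weak-$*$ continuous in time. We use [CKV, Theorem 1.2]:

> **(U)** Two bounded solutions on an open interval that agree at one time are equal.

The same paper stresses that no robust method was known for obtaining a priori bounds, because the classical conserved quantities are infinite. We supply such a method and show that its conclusions are optimal.

### Results

Let $P_N$ be the Fourier multiplier $\chi_0(\xi/N)$, where $\chi_0\in C_c^\infty(-1,1)$ is real, even and equal to $1$ on $[-\frac12,\frac12]$. The Hölder–Zygmund space $C^s$ has the norm
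$$\|f\|_{C^s}=\|f\|_\infty+\sup_{N>0}N^s\|f-P_Nf\|_\infty .$$
Write $C_b^\infty=\bigcap_sC^s$. A *strip* is a set $[-T,T]\times\mathbb R$.

**Theorem 1.** *Let $s>3/2$. For every $q_0\in C^s$, (KdV) has a unique global solution that is bounded on every strip. It is uniformly continuous on every strip, and:*

*(a) If $\|q_0\|_{C^s}\le M$ with $M\ge1$, then*
$$\|q(t)\|_\infty\le C_sM\,(1+M^{3/2}|t|)^{2/(2s+1)}.$$

*(b) On bounded subsets of $C^s$, the map $q_0\mapsto q$ is uniformly continuous from $L^\infty(\mathbb R)$ to $L^\infty$ of any strip.*

*(c) If $q_0$ is almost periodic, then every $q(t)$ is almost periodic with the same frequency module.*

*(d) If $q_0\in C_b^\infty$, then $q$ is smooth and $\|\partial_x^lq(t)\|_\infty\le C_{l,\varepsilon}(1+|t|)^\varepsilon$ for all $l\geq0$ and $\varepsilon>0$. The constants are uniform on bounded subsets of $C_b^\infty$.*

**Corollary.** *For every $\omega\in\mathbb R^d$ and $U_0\in C^\infty(\mathbb T^d)$, the solution with datum $U_0(\omega x)$ equals $U(t,\omega x)$ for some $U\in C^\infty(\mathbb R\times\mathbb T^d)$.*

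**Theorem 2.** *(a) There are limit-periodic $q_0$ of arbitrarily small $C^{3/2}$ norm for which (KdV) has no bounded solution on any interval $[0,T]$.*

*(b) For every $s>3/2$ and all large $t$,*
$$\sup_{\|q_0\|_{C^s}\le1}\|q(t)\|_\infty\ge c_s\,t^{2/(2s+1)}.$$

Let $\mathcal L$ be the closure in $C_b^\infty$ of the smooth functions with an integer period. It is a Fréchet space of limit-periodic functions.

**Theorem 3.** *For $q_0$ in a dense $G_\delta$ subset of $\mathcal L$, and for every $x\in\mathbb R$,*
$$\limsup_{t\to+\infty}q(t,x)=+\infty,\qquad \liminf_{t\to+\infty}q(t,x)=-\infty .$$

**What is new.** Theorem 1 lowers the regularity needed for global existence from five derivatives to the exact threshold. To my knowledge, the growth bounds and Theorems 2 and 3 are also new. I claim no priority for qualitative statements about very smooth data, which lie close to [Ko, Z1, Z2, KWXZ]. Theorem 3 shows that Deift's conjecture generically fails in a strong sense: the solution is not even bounded.

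**Method.** The reflection coefficient is conserved at real energies, but this is useless when the spectrum is singular. We show that it is *almost* conserved at energies $E+iy$ with $E\sim N^2$, for times up to $1/(yN)$. The trace formula of Gesztesy and Simon [GS] then gives a pointwise bound on $q$. The idea of using the reflection coefficient near the real axis is taken from [Ko]. Our contour estimates are in the spirit of Deift and Killip [DK].

We use freely the classical global theory of KdV for Schwartz and smooth periodic data, and of defocusing mKdV for Schwartz data.

## 2. Weyl functions

Let $q$ be real and bounded. For $z\in\mathbb C_+$ or $z<-\|q\|_\infty$, let $\psi_\pm$ solve $-\psi''+q\psi=z\psi$ and be square integrable at $\pm\infty$. The Weyl functions $m_\pm=\pm\psi_\pm'/\psi_\pm=a_\pm+ib_\pm$ satisfy
$$\pm m_\pm'+m_\pm^2=q-z.$$
By Sturm comparison,
$$\sqrt{\tau-A}\le -m_\pm(x,-\tau)\le\sqrt{\tau+A}\qquad\text{if }|q|\le A<\tau. \tag{1}$$
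Put
$$S=m_++m_-,\qquad g=-1/S,\qquad h=m_+m_-/S.$$
Here $g$ is the diagonal Green function. The functions $m_\pm,g,h$ are Herglotz in $z$, that is, analytic self-maps of $\mathbb C_+$. By the Schwarz–Pick lemma, every Herglotz function satisfies
$$|f(E+iv)|\le (V/v)\,|f(E+iV)|,\qquad 0<v\le V. \tag{2}$$

Let $\varrho(u,v)=|u-v|/|u-\bar v|$ be the pseudohyperbolic metric on $\mathbb C_+$. Define
$$R=\varrho(m_+,-\overline{m_-})=\frac{|m_++\overline{m_-}|}{|S|},\qquad \mathcal T=1-R^2=\frac{4b_+b_-}{|S|^2},\qquad \alpha=\arg S-\frac\pi2 .$$
Since $|\sin\alpha|=|\operatorname{Re}S|/|S|\le R$, we have
$$|\alpha|\le\tfrac\pi2R. \tag{3}$$

**Lemma 4.** *Let $q$ be Schwartz or smooth periodic, $y=\operatorname{Im}z>0$, and $m=m_+=a+ib$. Let $\mu(x)$ be bounded and $C^1$, with $\beta=\operatorname{Im}\mu$ bounded below by a positive constant. Put*
$$e=\mu'+\mu^2-q+z,\quad \sigma=\frac{m-\mu}{m-\bar\mu},\quad \rho=|\sigma|,\quad \Lambda=-\log(1-\rho^2),\quad D=\Big(\frac1b+\frac1\beta\Big)\rho^2 .$$
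*Then*
$$\Lambda'=yD+\operatorname{Im}(\bar e\sigma)/\beta,\qquad \rho\le\|e\|_\infty/y. \tag{4}$$

*Proof.* With $w=m-\bar\mu$ we have $e^\Lambda=|w|^2/(4b\beta)$ and
$$w'=-(m+\bar\mu)w-2iy-\bar e,\qquad b'=-2ab-y,\qquad \beta'=-2\beta\operatorname{Re}\mu-y+\operatorname{Im}e .$$
Hence
$$\Lambda'=y\Big(\frac1b+\frac1\beta-\frac{4(b+\beta)}{|w|^2}\Big)-2\operatorname{Re}\frac{\bar e}{w}-\frac{\operatorname{Im}e}\beta .$$
The bracket equals $D$, and $1/w=(1-\sigma)/(2i\beta)$. This gives the identity.

In particular $\Lambda'\ge\rho(y\rho-\|e\|_\infty)/\beta$. If $\rho(x_0)>\|e\|_\infty/y$, then $\Lambda\to\infty$ as $x\to+\infty$. This is impossible, because $m$ is periodic or tends to $i\sqrt z$. ∎

Reflecting $x\mapsto-x$ gives the corresponding statement for $m_-$. From $\rho\ge|b-\beta|/(b+\beta)$ and $|m-\mu|\le\rho(|m-\mu|+2\beta)$ we also get
$$\rho\le\tfrac12\quad\Longrightarrow\quad b\ge\beta/3\ \text{ and }\ |m-\mu|\le4\beta\rho. \tag{5}$$

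For $N\ge1$, define the energy average
$$\langle f\rangle=\int_1^9f(N^2u)\,(u-1)^2(9-u)^2\,du$$
and the rectangle $\Pi=[N^2,9N^2]+i[0,N^2]$. If $f$ is analytic near $\Pi$, we may move the contour to the other three sides of $\Pi$. The weight has double zeros at the endpoints, so
$$|f(\zeta)|\le K\Big(\frac{N^2}{\operatorname{Im}\zeta}\Big)^2\text{ on }\Pi\quad\Longrightarrow\quad|\langle f\rangle|\lesssim K. \tag{6}$$
In expressions such as $\langle R^2\rangle$, we evaluate at $z=E+iy$ and average over $E$, with $x$ and $y$ fixed.

## 3. Almost conservation of the reflection coefficient

**Proposition 5.** *Let $q$ be a Schwartz solution with $|q|\le A$ on $[0,T]\times\mathbb R$. Suppose $A\le16N^2$, $0<y\le N^2$ and $\theta:=yNT\le1$. Then for every $x$ and $t\in[0,T]$,*
$$\langle R(t)^2\rangle\lesssim\langle R(0)^2\rangle+N^{-4}(y^2+\theta A^2),$$
*with an absolute constant.*

*Proof.* Write $\kappa=\sqrt E$ and $B=A+y\le17N^2$.

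**Step 1: an identity containing no derivatives of $q$.** By the Lax pair, the Jost solutions obey $\psi_t=(2q+4z)\psi_x-q_x\psi+c_\pm(z)\psi$. Therefore
$$\partial_tm_\pm=2q_xm_\pm\pm\big[(2q+4z)(q-z-m_\pm^2)-q_{xx}\big].$$
Adding these equations, and separately taking their imaginary parts, gives
$$\partial_t\log S=2q_x-(2q+4z)(m_+-m_-),$$
$$\partial_t\log b_\pm=2q_x\pm\Big[\frac{y(2q-8E-4a_\pm^2+4b_\pm^2)}{b_\pm}-2(2q+4E)a_\pm\Big].$$
It follows that
$$\partial_t\log\mathcal T=-y\sum_\pm\pm\frac{4|m_\pm|^2+8E-2q}{b_\pm},\qquad \partial_t\alpha=-\sum_\pm\pm\big[(2q+4E)b_\pm+4ya_\pm\big].$$
Define the corrected quantity $Y=1-\mathcal T\exp(y\alpha/E)$. Then
$$\partial_tY=y\,\mathcal T\exp(y\alpha/E)\,(J_+-J_-), \tag{7}$$
where
$$J_\pm=\frac{4a_\pm^2+8(b_\pm-\kappa)^2}{b_\pm}+\frac1E\Big(2q\,\frac{b_\pm^2-\kappa^2}{b_\pm}+4ya_\pm\Big).$$
We have dropped from each $J_\pm$ the constant $16\kappa$, which cancels in (7).

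Let $d_\pm=|m_\pm-i\kappa|^2/b_\pm$. Omitting subscripts, both $|a|$ and $|b^2-\kappa^2|/b$ are at most
$$|m-i\kappa||m+i\kappa|/b=\sqrt{d(d+4\kappa)}.$$
Hence
$$|J_\pm|\le8d_\pm+4BE^{-1}\big(d_\pm+2\sqrt{\kappa d_\pm}\big)\lesssim d_\pm+B^2N^{-3}. \tag{8}$$

**Step 2: an analytic function.** Set
$$p_\pm(\zeta)=m_\pm(\zeta+iy)-i\sqrt\zeta,\qquad F(\zeta)=\frac{p_+p_-}{S(\zeta+iy)}=h(\zeta+iy)+\zeta g(\zeta+iy)-i\sqrt\zeta .$$
At $\zeta=E$ we have $S=p_++p_-+2i\kappa$. Expanding,
$$\operatorname{Im}(p_+p_-\bar S)=b_-|p_+|^2+b_+|p_-|^2-\kappa|p_++\overline{p_-}|^2.$$
Dividing by $|S|^2$ gives
$$\mathcal T(d_++d_-)=4\operatorname{Im}F+4\kappa R^2. \tag{9}$$

We claim that $|F(\zeta)|\lesssim NB^2/v^2$ on $\Pi$, where $v=\operatorname{Im}\zeta$.

For $2B\le v\le34N^2$, apply Lemma 4 at $z=\zeta+iy$ with the constant $\mu=i\sqrt\zeta$. Here $e=iy-q$, so $\rho\le B/v\le\frac12$. By (5), $|p_\pm|\lesssim NB/v$ and $b_\pm\gtrsim N$. This proves the claim in that range. It also gives $|h|+N^2|g|\lesssim N$ at $v=2B$.

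For $v<2B$, inequality (2) now yields $|F|\lesssim NB/v\lesssim NB^2/v^2$. The claim follows, and (6) gives
$$|\langle F\rangle|\lesssim B^2N^{-3}. \tag{10}$$

**Step 3: Gronwall's inequality.** By (3), $|Y-R^2|\lesssim yN^{-2}R$. So for a suitable absolute constant $C$, the quantity $Z=\langle Y\rangle+Cy^2N^{-4}$ is comparable to $\langle R^2\rangle+y^2N^{-4}$. By (7)–(10),
$$|\partial_tZ|\lesssim yN\,(Z+B^2N^{-4}).$$
Since $yNT=\theta\le1$, we conclude that $Z(t)\lesssim Z(0)+\theta B^2N^{-4}$. ∎

## 4. The reflection coefficient of a Hölder potential

**Proposition 6.** *For each $s>0$ there is $N_*\ge1$ with the following property. If $q$ is Schwartz, $\|q\|_{C^s}\le1$, $N\ge N_*$ and $0<y\le N^2$, then for every $x$,*
$$\langle R^2\rangle\lesssim_s y^{-1}N^{-2s-2}+y^2N^{-4}.$$

*Proof.* **Step 1: an approximate Weyl function.** Let
$$\Omega=\{z:\operatorname{Re}z>\tfrac45N^2,\ |z|<20N^2\},\qquad k=\sqrt z.$$
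On $\Omega$ we have $2\operatorname{Re}k>1.7N$. Consider functions with Fourier support in $[-N,N]$. On these, $\partial_x+2ik$ is inverted by convolution with a kernel of $L^1$ norm $O(1/N)$, analytic in $z$. To see this, cut off the symbol $1/(i\xi+2ik)$ smoothly to $|\xi|\le\frac32N$.

Fix an integer $n\ge s/2$ and define
$$u_1=(\partial_x+2ik)^{-1}P_{N/n}q,\qquad u_j=-(\partial_x+2ik)^{-1}\sum_{l=1}^{j-1}u_lu_{j-l}\quad(2\le j\le n).$$
By induction, $u_j$ has Fourier support in $[-jN/n,jN/n]$ and $\|u_j\|_\infty\lesssim N^{1-2j}$.

Put $\mu=ik+\sum_ju_j$. Its error in the Riccati equation is
$$e=\mu'+\mu^2-q+z=P_{N/n}q-q+\sum_{j,l\le n,\ j+l>n}u_ju_l.$$
Thus $\mu$ and $e$ are analytic on $\Omega$, and for large $N$,
$$|\mu|\lesssim N,\qquad \operatorname{Im}\mu\ge N/2,\qquad |e|\lesssim N^{-s}. \tag{11}$$
We use the notation of Lemma 4 with this $\mu$.

**Step 2: the error is quadratic on average.** Write $f^*(z)=\overline{f(\bar z)}$. At $z=E+iy$, the quantity $\bar e\sigma/\beta$ is the value at $\zeta=E$ of
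$$G(\zeta)=\frac{2i\,e^*(\zeta-iy)}{\mu(\zeta+iy)-\mu^*(\zeta-iy)}\cdot\frac{m(\zeta+iy)-\mu(\zeta+iy)}{m(\zeta+iy)-\mu^*(\zeta-iy)} .$$
Both denominators have imaginary part at least $N/2$, so $G$ is analytic near $\Pi$. The first factor is $O(N^{-s-1})$. Since $|\mu|\lesssim N$, the second factor is $O(\rho(\zeta+iy))$, which is $O(N^{-s}/\operatorname{Im}\zeta)$ by (4).

Now (6) gives $|\langle G\rangle|\lesssim N^{-2s-3}$. Therefore
$$\partial_x\langle\Lambda\rangle\ge y\langle D\rangle-CN^{-2s-3}. \tag{12}$$

**Step 3: $D$ controls $\Lambda$.** We claim that
$$\Lambda(x)\lesssim ND(x)+N^2\int_x^{x+1/N}D. \tag{13}$$
Let $\psi=\psi_+$. The function $b|\psi|^2=\operatorname{Im}(\psi'\bar\psi)$ has derivative $-y|\psi|^2$, so it decreases. Since $|\psi''|\lesssim N^2|\psi|$, the rescaled Sobolev inequality gives
$$|\psi'(x)|^2+N^2|\psi(x)|^2\lesssim N^3\int_x^{x+1/N}|\psi|^2 .$$
Divide by $Nb(x)|\psi(x)|^2$ and use the monotonicity. This yields
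$$\exp\Lambda(x)\lesssim\frac{|m(x)|^2+N^2}{Nb(x)}\lesssim N^2\int_x^{x+1/N}\frac1b .$$
By (5), we always have $1/b\le3/\beta+4D$. Hence
$$\exp\Lambda(x)\le C_1+C_1N^2\int_x^{x+1/N}D.$$
If $\exp\Lambda(x)\ge2C_1$, this gives (13). Otherwise $\Lambda\le\exp\Lambda-1=\rho^2\exp\Lambda\le2C_1\beta D$ at $x$, and (13) holds again.

**Step 4: integration.** Let $\eta=cy/N$ with $0<c\le1$, so that $\eta\le N$. The function $\langle\Lambda\rangle$ is bounded on $[x_0,\infty)$. By (12),
$$\langle\Lambda\rangle(x_0)\le\int_{x_0}^\infty \exp(-\eta(x-x_0))\big(\eta\langle\Lambda\rangle-y\langle D\rangle+CN^{-2s-3}\big)\,dx .$$
If $c$ is a small constant, (13) shows that the first two terms have nonpositive total integral. Since $\rho^2\le\Lambda$, we obtain
$$\langle\varrho(m_+,\mu)^2\rangle\lesssim y^{-1}N^{-2s-2}.$$

The function $-\mu^*(-x,z)$ is analytic in $z$ and satisfies (11) for the potential $q(-x)$. So the same bound holds for $\varrho(m_-,-\mu^*)=\varrho(-\overline{m_-},\mu(\bar z))$. Finally,
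$$R\le\varrho(m_+,\mu(z))+\varrho(\mu(z),\mu(\bar z))+\varrho(\mu(\bar z),-\overline{m_-}).$$
The middle term is $O(y/N^2)$ by (11) and Cauchy's estimate. ∎

## 5. The a priori bound

**Proposition 7.** *Let $s>3/2$, $\gamma=(2s-3)/4$ and $T\ge1$. All Schwartz solutions with $\|q(0)\|_{C^s}\le1$ satisfy*
$$|q|\le A_T:=C_sT^{2/(2s+1)}\quad\text{on }[-T,T]\times\mathbb R .$$
*They are uniformly equicontinuous on this strip. If $j$ is an integer with $0\le2j<\gamma$, then $|\partial_x^lq|\lesssim_sA_T^{n_j}$ there for $l\le2j$, where $n_j$ depends only on $j$.*

*Proof.* By the symmetry $q(t,x)\mapsto q(-t,-x)$, it suffices to treat $t\in[0,T]$.

**The trace formula.** Fix $(t,x)$. The bounded harmonic function $\frac2\pi\alpha=1-\frac2\pi\arg g$ is the Poisson integral of a function $\nu$ with $|\nu|\le1$. The flow is isospectral, so the spectrum lies in $[-1,\infty)$. Below the spectrum $g>0$, and hence $\nu=1$. Thus $f=\nu-\mathbf 1_{(-\infty,0)}$ vanishes below $-1$.

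Let $\Phi(\tau)=\log(2\sqrt\tau\,g(x,-\tau))$ and $\Psi(u)=(1+u)^{-1}(1+u/2)^{-1}$. Subtract the Herglotz representation of $\log g$ for the zero potential from that for $q$. For $\tau\ge2$ this gives
$$Q_\tau:=-4\tau\big(\Phi(\tau)-\Phi(2\tau)\big)=\int_{-1}^\infty f(\lambda)\Psi(\lambda/\tau)\,d\lambda. \tag{14}$$
The classical expansion of the diagonal Green function [GD] begins with $\Phi(\tau)\sim-q/(2\tau)$. It gives, as $\tau\to\infty$,
$$Q_\tau\sim\sum_{j\ge0}H_j\tau^{-j},\qquad H_0=q,\qquad H_j=c_j\partial_x^{2j}q+\mathcal P_j(q,\dots,\partial_x^{2j-2}q). \tag{15}$$
Here $c_j\neq0$ and the $\mathcal P_j$ are universal polynomials.

**One energy block.** Let $\varphi\in C^2$ be supported in $[2,8]$, and let $K_v$ be the Poisson kernel. Since $K_v$ is even, second differences give
$$\|\varphi-K_v*\varphi\|_{L^1}\lesssim\|\varphi\|_{W^{2,\infty}}\int K_v(u)\min(u^2,1)\,du\lesssim v\,\|\varphi\|_{W^{2,\infty}}.$$
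Take $v=y/N^2$ and use $K_y*\nu=\frac2\pi\alpha(\cdot+iy)$ together with (3). We get
$$\Big|\int f(\lambda)\varphi(\lambda/N^2)\,d\lambda\Big|\lesssim\big(N^2\langle R^2\rangle^{1/2}+y\big)\|\varphi\|_{W^{2,\infty}}. \tag{16}$$

**Choice of parameters.** Let $A=\max(A_T,\sup_{[0,T]\times\mathbb R}|q|)$, which is finite. For $l\ge0$ and a constant $\delta\in(0,1)$ to be chosen, set
$$N_l^2=2^lA/16,\qquad\theta_l=\delta^22^{-l\gamma},\qquad y_l=\theta_l/(N_lT).$$
Given $\delta$, take $C_s$ so large that $N_0\ge N_*$ and $A^{1+\gamma}\ge\delta^{-2}T^{1/2}$. This is possible because $1+\gamma=(2s+1)/4$.

Propositions 5 and 6 apply with $(N,y)=(N_l,y_l)$. Since $y_l\le\theta_l^{1/2}A$, the bracket in (16) is at most a constant times
$$\theta_l^{-1/2}T^{1/2}N_l^{-2\gamma}+\theta_l^{1/2}A\ \lesssim\ 2^{-l\gamma/2}\big(\delta^{-1}T^{1/2}A^{-\gamma}+\delta A\big)\ \lesssim\ 2^{-l\gamma/2}\delta A. \tag{17}$$
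The implicit constants depend only on $s$.

**Summation.** Choose a smooth $\chi\ge0$ supported in $[2,8]$ with $\sum_{l\in\mathbb Z}\chi(2^{-l}u)=1$ for $u>0$. Split (14) into the blocks cut out by $\chi(\lambda/N_l^2)$, $l\ge0$, and a remainder supported in $[-1,4N_0^2]$.

The remainder is at most $2+4N_0^2+o(1)$ in absolute value as $\tau\to\infty$. The functions $\chi(u)\Psi(N_l^2u/\tau)$ are bounded in $W^{2,\infty}$, uniformly in $l$ and $\tau$. By (15)–(17),
$$|q(t,x)|\le2+A/4+C\delta A.$$
Fix $\delta$ with $C\delta\le1/8$. Since $A\ge16$, we get $\sup|q|\le A/2$. By the definition of $A$, this forces $A=A_T$.

**Equicontinuity.** The $W^{2,\infty}$ norm of $\chi(u)(\Psi(N_l^2u/\tau)-1)$ is $O(\min(1,N_l^2/\tau))$. By (17), $Q_\tau\to q$ uniformly in $(t,x)$ and in the solution. Also $\partial_x\Phi=m_+-m_-$, so by (1) each $Q_\tau$ with $\tau>A$ is uniformly Lipschitz in $x$. This gives equicontinuity in $x$.

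By the equation, each fixed spatial mollification of $q$ is uniformly Lipschitz in $t$. Equicontinuity in $t$ follows.

**Derivatives.** Regard (14) as a function of $1/\tau\in[0,\frac12]$. Differentiating the $l$-th block $j$ times costs a factor $O(N_l^{2j})$. For $2j<\gamma$, the differentiated series converges uniformly by (17). So this function is $C^j$, and its $j$-th Taylor coefficient at $0$ is $O(A^{j+1})$. By (15), that coefficient is $H_j$.

The derivative bounds follow by induction on $j$, using the Landau–Kolmogorov inequality for odd derivatives. ∎

## 6. Proofs of Theorem 1 and the Corollary

Approximate $q_0$ by the Schwartz functions $\chi_0(x/n)P_nq_0$. They converge to $q_0$ locally uniformly and have $C^s$ norm at most $CM$. The scaling $q\mapsto\lambda^{-2}q(\lambda^{-3}t,\lambda^{-1}x)$ with $\lambda^2=CM$ brings them into the unit ball.

By Proposition 7 and Arzelà–Ascoli, a subsequence of the corresponding solutions converges locally uniformly. The limit solves (KdV), is uniformly continuous on strips, and satisfies (a). It is unique by (U). For (d), apply the derivative bounds with $s$ arbitrarily large.

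Let $\mathcal F$ be the family of solutions with $\|q_0\|_{C^s}\le M$. It is invariant under spatial translations, and it is bounded and equicontinuous on strips. We claim:

> For all $t_0$, $T$ and $\varepsilon>0$ there is $\delta>0$ such that, for $q,\tilde q\in\mathcal F$, the bound $\|q(t_0)-\tilde q(t_0)\|_\infty<\delta$ implies $|q-\tilde q|<\varepsilon$ on $[-T,T]\times\mathbb R$.

Otherwise, take a sequence of counterexamples and translate the points of discrepancy to $x=0$. Locally uniform limits are then distinct solutions, bounded on strips, that agree at $t_0$. This contradicts (U).

The case $t_0=0$ is (b). Next take $\tilde q$ to be a translate of $q$. For any two times, the claim shows that every $\delta$-almost period at one time is an $\varepsilon$-almost period at the other. This gives (c), by the module containment theorem [Fi, Theorem 4.5]. ∎

*Proof of the Corollary.* Let $\partial=\omega\cdot\nabla$. The standard energy method gives a smooth local solution of $U_t+\partial^3U=6U\partial U$ on $\mathbb T^d$. It continues as long as its Sobolev norms stay bounded.

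Each function $U(t,\theta+\omega x)$ solves (KdV). By (U) and Theorem 1(d), every norm $\|\partial^KU\|_\infty$ is bounded on bounded parts of the lifespan.

In the $H^n$ energy estimate, the top-order term is $O(\|\partial U\|_\infty\|U\|_{H^n}^2)$. The other terms are bounded by $\|U\|_{H^n}$ times the $L^2$ norms of products $\nabla^iU\,\nabla^j\partial U$, with $i\ge1$ and $l=i+j\le n$.

Decompose $U=\sum_{N\ge1}U_N$ dyadically in the frequency of $\partial$. Then $\|\partial U_N\|_\infty\lesssim N^{1-K}$ and $\|\partial U_N\|_{H^l}\lesssim N\|U\|_{H^l}$. The Hölder and Gagliardo–Nirenberg inequalities give
$$\|\nabla^iU\,\nabla^j\partial U\|_2\le\|\nabla^iU\|_{2l/i}\sum_N\|\nabla^j\partial U_N\|_{2l/j}\lesssim\|U\|_{H^l}\sum_NN^{1-Ki/l}.$$
The sum converges for $K>n$. Gronwall's inequality now bounds every $H^n$ norm on bounded time intervals. ∎

## 7. Nonexistence in $C^{3/2}$

We superpose wave packets that focus at prescribed times. Focusing of almost periodic data for the linear Airy equation appears in [CKV].

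**Lemma 8.** *Let $u$ be a smooth $p$-periodic solution of mean zero, and let $0<t_*\le1$ and $a>0$. For every large $N$ there is a trigonometric polynomial $f$, with period in $p\mathbb N$ and frequencies in $N\le|\xi|\le2N$, such that*
$$\|f\|_\infty\le C_0\,a\,t_*^{-1/2}N^{-3/2},\qquad \max\tilde u(t_*)\ge\max u(t_*)+a/2.$$
*Here $\tilde u$ is the solution with datum $u(0)+f$, and $C_0$ is absolute.*

*Proof.* Let $x_*$ maximize $u(t_*)$. Fix a real $\phi$ with $\phi(0)=1$ and $\hat\phi\in C_c^\infty(\{1<|\xi|<2\})$. Solve $v_t+v_{xxx}=0$ with $v(t_*)=a\phi(N(x-x_*))$. By Plancherel's theorem and van der Corput's lemma, for $-2\le j\le1$,
$$\|\partial_x^jv(t)\|_2\le CaN^{j-1/2},\qquad\|\partial_x^jv(t)\|_\infty\le CaN^{j-3/2}|t-t_*|^{-1/2}. \tag{18}$$

Replace $v$ by its periodization with a sufficiently large period $\ell\in p\mathbb N$. Then (18) holds on $\mathbb R/\ell\mathbb Z$ for $0\le t\le t_*$, with $2C$ in place of $C$. Moreover $v(t_*)\ge3a/4$ on $|x-x_*|\le c/N$. Put $f=v(0)$.

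From now on, constants may depend on $u$ and $a$, but not on $N$ or $\ell$. Let $U=\partial_x^{-1}u$, which is periodic, and define
$$\tilde v=v+2U\partial_x^{-1}v+2U^2\partial_x^{-2}v,\qquad w=u+\tilde v.$$
For any Airy solution $V$ and smooth $G$,
$$(\partial_t+\partial_x^3)(GV)=3G_xV_{xx}+3G_{xx}V_x+(G_t+G_{xxx})V.$$
Hence $(\partial_t+\partial_x^3)\tilde v$ and $6(u\tilde v)_x$ both equal
$$6(uv)_x+12uUv+O(|\partial_x^{-1}v|+|\partial_x^{-2}v|).$$
The residual $\mathcal E=w_t+w_{xxx}-6ww_x$ is therefore $-6\tilde v\tilde v_x+O(|\partial_x^{-1}v|+|\partial_x^{-2}v|)$. By (18),
$$\int_0^{t_*}\|\mathcal E\|_2\,dt\lesssim N^{-1},\qquad\int_0^{t_*}\|w_x\|_\infty\,dt\lesssim1,\qquad\|\tilde u(0)-w(0)\|_2\lesssim N^{-3/2}.$$

The energy inequality $\frac d{dt}\|\tilde u-w\|_2\le3\|w_x\|_\infty\|\tilde u-w\|_2+\|\mathcal E\|_2$ now gives
$$\|(\tilde u-u-v)(t_*)\|_2\lesssim N^{-1}.$$
Averaging over $|x-x_*|\le c/N$ yields $\max\tilde u(t_*)\ge u(t_*,x_*)+3a/4-O(N^{-1/2})$. ∎

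**Lemma 9.** *Let $u$ be a smooth periodic solution with $\max u(t_*)>K\ge1$. There is $\delta>0$ such that no bounded solution $q$ on $[0,t_*]$ satisfies both $|q|\le K$ and $\|q(0)-u(0)\|_\infty\le\delta$.*

*Proof.* Suppose $q$ is such a solution. We bound $\delta$ from below. Constants depend only on $u$, $K$ and $t_*$.

Let $\kappa^2=2\sup_{[0,t_*]\times\mathbb R}|u|$. For $|V|\le\kappa^2/2$, let $r[V]=-m_-(\cdot,-\kappa^2)$ for the potential $V$. Then $r'+r^2=V+\kappa^2$, and $\kappa/2\le r\le2\kappa$ by (1). Subtracting two Riccati equations gives
$$|r[V_1]-r[V_2]|(x)\le\int_{-\infty}^xe^{-\kappa(x-x')}|V_1-V_2|(x')\,dx'. \tag{19}$$

Let $q^\epsilon$ be a spatial mollification of $q$. It solves (KdV) with forcing $\partial_xf^\epsilon$, where
$$f^\epsilon=3\big((q^2)^\epsilon-(q^\epsilon)^2\big)\to0\quad\text{boundedly a.e.}$$
By (19), $r=r[q^\epsilon]$ and its $x$-derivatives are Lipschitz in $t$. Miura's identity reads
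$$(\partial_x+2r)G^\epsilon=\partial_xf^\epsilon,\qquad G^\epsilon:=r_t+r_{xxx}-6(r^2-\kappa^2)r_x .$$
Thus $G^\epsilon=f^\epsilon-(\partial_x+2r)^{-1}(2rf^\epsilon)$, which also tends to $0$ boundedly a.e. The function $\tilde r=r[u]$ solves the same equation with $G=0$.

The difference $d=r-\tilde r$ satisfies
$$d_t+d_{xxx}=(Pd)_x+G^\epsilon,\qquad P=2(r^2+r\tilde r+\tilde r^2)-6\kappa^2.$$
By the Riccati equation, $d$, $d_x$, $P$ and $P_x$ are bounded uniformly in $\epsilon$. For $\phi_L=L^{-1}\operatorname{sech}(x/L)$ with $L\ge1$,
$$\frac d{dt}\int d^2\phi_L=\int(P_xd^2+2G^\epsilon d)\phi_L-\int(3d_x^2+Pd^2)\phi_L'+\int d^2\phi_L''' .$$
The last two integrals are $O(1/L)$. Apply Gronwall's inequality, let $\epsilon\to0$, and use (19). For $d_*=r[q(t_*)]-r[u(t_*)]$ we obtain
$$\int d_*^2\phi_L\lesssim\delta^2+1/L.$$

On the other hand, $(u-q)(t_*)\ge c>0$ on a periodic family of intervals, and
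$$(q-u)(t_*)=d_*'+\big(r[q(t_*)]+r[u(t_*)]\big)d_*.$$
Testing against translates of a fixed bump shows that $d_*$ has $L^2$ norm $\gtrsim1$ on each of these intervals. Hence $\int d_*^2\phi_L\gtrsim1$ for large $L$, and $\delta\gtrsim1$. ∎

*Proof of Theorem 2(a).* Fix $\varepsilon>0$ and start from $u=0$. At stage $n$, apply Lemma 8 repeatedly with $t_*=1/n$ and $a=\varepsilon n^{-1/2}$. After finitely many steps we obtain a periodic solution $u_n$ with $\max u_n(1/n)>n$. Let $\delta_n$ be given by Lemma 9 with $K=n$.

The increments $f_i$ from all stages satisfy $\|f_i\|_\infty\le C_0\varepsilon N_i^{-3/2}$. Choose $N_{i+1}\ge2N_i$ so large that, for every $n$, the increments added after stage $n$ have total supremum norm at most $\delta_n$.

Then $q_0=\sum_if_i$ is limit-periodic, and its lacunary structure gives $\|q_0\|_{C^{3/2}}\lesssim\varepsilon$. Also $\|q_0-u_n(0)\|_\infty\le\delta_n$ for all $n$. A bounded solution on $[0,T]$ would contradict Lemma 9 as soon as $n>\max(1/T,\sup|q|)$. ∎

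## 8. Sharpness of the growth rate

*Proof of Theorem 2(b).* We construct dispersing solutions of the mKdV equation $r_t+r_{xxx}=6r^2r_x$, using a logarithmic phase correction as in Ozawa [O]. We then reverse time and rescale.

**An approximate solution.** For $t\ge2$ and $\eta=x/t<0$, put $\xi=\sqrt{-\eta/3}$ and $\Theta=-2t\xi^3$. Then $\Theta_x=\xi$ and $\Theta_t=\xi^3$. Fix a real, nonzero $a_0\in C_c^\infty(-2,-1)$ and set
$$a(t,\eta)=a_0(\eta)\,e^{6i\xi a_0(\eta)^2\log t},\qquad w=2\operatorname{Re}\Big[t^{-1/2}ae^{i\Theta}-t^{-3/2}\frac{a^3}{4\xi^2}e^{3i\Theta}\Big].$$
Using $\eta=-3\xi^2$ and $\xi\,\partial_\eta\xi=-1/6$, one finds
$$(\partial_t+\partial_x^3)(t^{-1/2}ae^{i\Theta})=t^{-1/2}(\partial_ta)(t,\eta)\,e^{i\Theta}+O(t^{-5/2}\log^2t).$$
On the third harmonic, $\partial_t+\partial_x^3$ acts to leading order as multiplication by $-24i\xi^3$. Hence $w_t+w_{xxx}$ and $6w^2w_x$ both equal
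$$2\operatorname{Re}\big[6i\xi t^{-3/2}(|a|^2ae^{i\Theta}+a^3e^{3i\Theta})\big]+O(t^{-5/2}\log^2t).$$
Their difference $\mathcal E$ is supported in $[-2t,-t]$, so $\|\mathcal E\|_2\lesssim t^{-2}\log^2t$.

Moreover, $\|\partial_x^jw\|_\infty\lesssim_jt^{-1/2}$ for all $j$, and $\|w(t)\|_2^2\to2\|a_0\|_2^2$. Take $a_0$ so small that $3\|(w^2)_x\|_\infty\le1/(4t)$.

**An exact solution.** For large $T$, let $r$ solve mKdV with $r(T)=w(T)$. The conservation laws bound $\|r(t)\|_{H^2}$ independently of $t$ and $T$. Put $d=r-w$ and $X(t)=\|d(t)\|_2$. By interpolation, $\|d\|_\infty\lesssim X^{3/4}$. The identity
$$\tfrac12\tfrac d{dt}X^2=3\int(w^2)_xd^2+2\int w_xd^3-\int\mathcal Ed$$
gives
$$|X'|\le\frac X{4t}+Ct^{-1/2}X^{7/4}+Ct^{-2}\log^2t .$$

Fix $t_0$ large, independently of $T$. At any $t\ge t_0$ where $X(t)=t^{-3/4}$, the right side is less than $\frac34t^{-7/4}$. Since $X(T)=0$, it follows that $X(t)<t^{-3/4}$ on $[t_0,T]$. Thus $r(t_0)$ has $L^2$ norm bounded below on $[-2t_0,-t_0]$. In particular $\|r(t_0)\|_\infty\ge c>0$, uniformly in $T$.

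**Rescaling.** The Miura transform $q=r_x+r^2$ solves KdV, and $\|q(T)\|_{C^s}\le CT^{-1/2}$. Evaluating at a maximum of $|r(t_0)|$ gives $\|q(t_0)\|_\infty\ge c^2$.

Define $\lambda\ge1$ by $C\lambda^{2+s}T^{-1/2}=1$. The solution $\lambda^2q(T-\lambda^3t,-\lambda x)$ has datum in the unit ball of $C^s$. Its amplitude is at least $c^2\lambda^2$ at the time
$$t=(T-t_0)/\lambda^3\asymp\lambda^{2s+1}.$$
As $T$ varies, this time takes all large values. ∎

## 9. Generic unboundedness

For a periodic potential $V$, let $\Gamma(V)$ be the total length of the bounded spectral gaps of $-\partial_x^2+V$. The next lemma is a smooth version of the thin-spectrum constructions in [A, DFL]. Its key inequality is of Last–Simon type [LS]; compare the appendix of [F].

**Lemma 10.** *For every $\Gamma_0$, the smooth $V$ with an integer period and $\Gamma(V)>\Gamma_0$ are dense in $\mathcal L$.*

*Proof.* Let $u$ be smooth with integer period $p$. Take a nonzero $\phi\in C_c^\infty(0,p)$, as small as we wish in $C_b^\infty$. Consider
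$$V_\epsilon=u+\sum_j\epsilon_j\phi(\cdot-jp),$$
where the $\epsilon_j\in\{0,1\}$ are independent fair bits. By [DSS], the Lyapunov exponent of this model is positive outside a discrete set of energies. By Fubini's theorem, we can fix $(\epsilon_j)$ so that the transfer matrices $M_n(E)$ over $[0,np]$ satisfy $\|M_n(E)\|\to\infty$ for a.e. $E$.

Let $V_n$ be the $np$-periodic extension of $V_\epsilon|_{[0,np]}$, and let $\Sigma_n$ be its spectrum. For $E$ inside a band, normalize the Floquet solution by $\operatorname{Im}(\psi'\bar\psi)=1$. There $m_-=-\overline{m_+}$, so
$$|\psi(x)|^2+|\psi'(x)|^2=2\operatorname{Im}(g+h)(x,E+i0).$$
The left side is the squared Hilbert–Schmidt norm of the unimodular fundamental matrix formed from $\operatorname{Re}\psi$ and $\operatorname{Im}\psi$. It takes the same value at $0$ and at $np$. Hence
$$\|M_n(E)\|\le2\operatorname{Im}(g+h)(0,E+i0).$$

At $z=i(2\|V_\epsilon\|_\infty+1)$, the function $g+h$ is bounded independently of $n$. This follows from Lemma 4 with $\mu=i\sqrt z$, together with (5). Since $g+h$ is Herglotz, for every bounded interval $J$ we get
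$$\sup_n\int_{\Sigma_n\cap J}\|M_n(E)\|\,dE<\infty .$$
Therefore $|\Sigma_n\cap J|\to0$. Take $J\subset[\|V_\epsilon\|_\infty,\infty)$ of length $\Gamma_0+1$. Then $\Gamma(V_n)>\Gamma_0$ for large $n$. ∎

We need three classical facts about smooth periodic potentials of fixed period and mean [MT, KP].

1. There are global Birkhoff coordinates in each Sobolev space $H^n$. The isospectral sets are the tori of constant actions $I_j$, and KdV acts on them linearly with frequencies $\omega_j(I)$. Finite-gap potentials, those with finitely many nonzero actions, are dense.
2. The $\omega_j$ are real analytic in any finite set of actions. At $I=0$, the matrix $(\partial\omega_j/\partial I_l)$ is a nonzero multiple of the identity.
3. On a finite-gap torus,
$$V(0)=\lambda_0+\sum_j(\lambda_j^-+\lambda_j^+-2\mu_j).$$
Here $\lambda_0$ is the bottom of the spectrum, and the Dirichlet eigenvalues $\mu_j$ range independently over the closed gaps $[\lambda_j^-,\lambda_j^+]$.

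*Proof of Theorem 3.* Let $\mathcal O_n$ consist of those $q_0\in\mathcal L$ for which some $T$ satisfies
$$\inf_x\max_{0\le t\le T}\big(\pm q(t,x)\big)>n\qquad\text{for both signs.}$$
This set is open by Theorem 1(b). We show that it is dense.

Take a nonempty open subset of $\mathcal L$. After shrinking it, we may assume $\|V\|_\infty\le K$ throughout. By Lemma 10, it contains a periodic $V$ with $\Gamma(V)>n+K$. This inequality survives small perturbations of the same period, since each gap endpoint depends continuously on $V$.

By fact 2, no nontrivial integer combination of $\omega_1,\dots,\omega_m$ vanishes identically as a function of $I_1,\dots,I_m$. By fact 1 and analyticity, we may therefore take $V$ to be finite-gap, with rationally independent frequencies for its open gaps. Its forward orbit is then dense in its isospectral torus.

This torus is translation invariant. By fact 3, the values of its elements at any given $x$ fill $[\lambda_0-\Gamma(V),\lambda_0+\Gamma(V)]$, and $|\lambda_0|\le K$. So for each $x$, the solution exceeds $n$ at some positive time and is below $-n$ at another. By continuity and compactness of a period, $V\in\mathcal O_n$.

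By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$. Each of its elements has the stated property. ∎
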